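\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\hh}{\widehat{h}}
\renewcommand{\phi}{\varphi}

\title{Cremona Transformations with Polynomial Degree Growth\\ of Non-integer Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We construct a birational transformation $f$ of $\PP^8$, with all dynamical degrees equal to $1$, such that the degree of $f^n$ in codimension $4$ grows like $n^{37/2}$. Thus a polynomially bounded degree sequence need not grow like an integer power of $n$. The construction also gives growth of order $n^8\log n$ in codimension $3$ on $\PP^6$, and of order $\sqrt{n}\,\lambda^n$ in codimension $2$ on $\PP^4$.
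\end{abstract}

\section{Introduction}

The $p$-th degree $\deg_p(f)$ of a birational transformation $f$ of $\PP^d$ is the degree of the strict preimage of a general linear subspace of codimension $p$. Its exponential growth under iteration is recorded by the dynamical degree
\[
\lambda_p=\lim_{n\to\infty}\deg_p(f^n)^{1/n}.
\]
We say that $f$ has \emph{zero entropy} if $\lambda_p=1$ for all $p$. We work over $\C$, and we write $a_n\asymp b_n$ if $a_n/b_n$ lies between two positive constants for all large $n$.

The next thing to ask about a degree sequence is whether
\begin{equation}\label{expected}
\deg_p(f^n)\asymp n^{k}\lambda_p^n\quad\text{for some integer } k\geq 0 .
\end{equation}
For $p=1$, Hasselblatt and Propp \cite[Question 9.6]{HP07} asked whether a polynomially bounded degree sequence must grow like an integer power of $n$. Silverman \cite[Conjecture 2]{Sil14} conjectured, also for $p=1$, that the exponent is an integer for every dominant rational map.

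The estimate \eqref{expected} holds in every codimension if $f$ is conjugate to an automorphism of a smooth projective variety, by the Jordan normal form. It also holds for monomial maps (\cite{Lin12}, see also \cite{FW12}) and for birational maps of surfaces \cite{DF01}. Recently Hu \cite{Hu26}, extending \cite{BFJ08} and \cite{DF21}, proved it with $k=0$ whenever $\lambda_p^2>\lambda_{p-1}\lambda_{p+1}$. He also proved that $\deg_p(f^n)=O(n^{2p(d-p)}\lambda_p^n)$ always holds. In particular, every degree sequence of a map of zero entropy is polynomially bounded, but this leaves open whether the order of growth is an integer. In the other direction, degree sequences need not satisfy a linear recurrence \cite{HP07}, and $\lambda_1$ can be transcendental \cite{BDJ20,BDJK24}. Neither phenomenon contradicts \eqref{expected}.

We show that \eqref{expected} is false, even in zero entropy.

\begin{Theorem}\label{main}
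For every $d\geq 8$ there is a birational transformation $f$ of $\PP^d$, defined over $\Q$ and of zero entropy, such that
\[
\deg_p(f^n)\asymp n^{37/2}\qquad\text{for } 4\leq p\leq d-4 .
\]
\end{Theorem}

Two variants of the construction work in smaller dimension and codimension.

\begin{Theorem}\label{variants}\leavevmode
\begin{enumerate}
\item For every $d\geq 6$ there is a birational transformation $f$ of $\PP^d$, defined over $\Q$ and of zero entropy, such that $\deg_p(f^n)\asymp n^8\log n$ for $3\leq p\leq d-3$.
\item For every $d\geq 4$ there is a birational transformation $f$ of $\PP^d$, defined over $\Q$, such that $\deg_p(f^n)\asymp \sqrt{n}\,\lambda^n$ for $2\leq p\leq d-2$, where $\lambda=(3+\sqrt5)/2$.
\end{enumerate}
\end{Theorem}

Since $\deg_{d-1}(f)=\deg_1(f^{-1})$, the only case of \eqref{expected} that remains for birational maps in general is $p=1$. We do not settle that case, which is the one stated in \cite{HP07} and \cite{Sil14}.

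Our maps act on an elliptic curve with several marked points and on one further coordinate $z$. The points are transformed by an integer matrix, and $z$ is multiplied by a function whose zeros and poles are torsion points. The middle degree is governed by the height of the accumulated multiplier at points of very small canonical height. At torsion points this multiplier is a modular unit, and its orders at the cusps are sums of values of the second Bernoulli polynomial \cite{KL81}. In Theorem \ref{main} these are combinations of quadratic Weyl sums, and the exponent $1/2$ comes from square root cancellation. The Fourier analysis of local heights that we use goes back to Hindry and Silverman \cite{HS88}; see also \cite{BP05}.

The argument has three steps. In Section \ref{section2} we construct the maps and express their degrees through degrees of field extensions. In Section \ref{section3} we interpret the latter as heights and reduce them to exponential sums. In Section \ref{section4} we estimate these sums, treating unipotent and hyperbolic matrices separately, and deduce Theorems \ref{main} and \ref{variants}.

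\section{Skew Products over Powers of an Elliptic Curve}\label{section2}

Let $V$ be an irreducible variety of dimension $d$. For rational functions $g_1,\dots,g_d$ on $V$ we put
\[
[g_1,\dots,g_d]=[\C(V):\C(g_1,\dots,g_d)]
\]
if they are algebraically independent, and $[g_1,\dots,g_d]=0$ otherwise. On a smooth projective model of $V$ on which all $g_i$ are morphisms to $\PP^1$, their polar divisors are nef, and $[g_1,\dots,g_d]$ is the intersection number of these divisors.

\begin{Lemma}\label{bracket}
We have $[gg',g_2,\dots,g_d]\leq[g,g_2,\dots,g_d]+[g',g_2,\dots,g_d]$. More generally, for every rational function $R$ in two variables there is a constant $C_R$ such that
\[
[R(g,g'),g_2,\dots,g_d]\leq C_R\big([g,g_2,\dots,g_d]+[g',g_2,\dots,g_d]\big)
\]
whenever $R(g,g')$ is defined.
\end{Lemma}
\begin{proof}
The polar divisors of $gg'$ and of $g+g'$ are at most the sum of the polar divisors of $g$ and $g'$. Intersecting with nef divisors preserves these inequalities. The bracket vanishes if its first entry is constant, and it is unchanged if that entry is inverted. Every $R$ is built from these operations.
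\end{proof}

\begin{Lemma}\label{degrees}
Let $f$ be a birational transformation of $\PP^d$, and let $g_1,\dots,g_d$ be a transcendence basis of $\C(\PP^d)$. Then
\[
\deg_p(f^n)\asymp\sum_{|I|=p,\ |J|=d-p}\big[(g_i\circ f^n)_{i\in I},(g_j)_{j\in J}\big],
\]
where $I$ and $J$ run over subsets of $\{1,\dots,d\}$.
\end{Lemma}
\begin{proof}
Choose a smooth projective birational model $V\to\PP^d$ on which the $g_i$ are morphisms. For a big and nef divisor $H$ on $V$, let $\deg_{p,H}(f^n)$ be the number $(\pi_2^*H)^p\cdot(\pi_1^*H)^{d-p}$ on a resolution of the graph of $f^n$. By \cite[Theorem 1]{Dan20} (see also \cite{DS05}), replacing $H$ by another big and nef divisor changes this number by a factor bounded above and below independently of the map. If $H$ is the pullback of a hyperplane, the number is $\deg_p(f^n)$. If $H$ is the sum of the polar divisors of the $g_i$, it is $p!\,(d-p)!$ times the stated sum.
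\end{proof}

We now construct the maps. Let $E$ be the elliptic curve
\[
y^2=x^3+tx+t
\]
over $\Q(t)$. Its discriminant is $\Delta=-16t^2(4t+27)$ and its $j$-invariant is $6912\,t/(4t+27)$. We will use the function
\[
u=\frac{y^4}{\Delta}=\frac{(x^3+tx+t)^2}{\Delta}\in\Q(t,x).
\]
Fix $s\in\{2,4,6\}$, and let $Z$ be a variety over $\Q$ whose function field is that of $E^s$. Thus $\dim Z=s+1$. A general point of $Z$ consists of a value of $t$ and a tuple $P=(P_0,\dots,P_{s-1})$ of points on the corresponding curve. The involution $P\mapsto -P$ acts birationally on $Z$. The following is a special case of a theorem of Belorousski \cite{Bel98}, and we include the short proof.

\begin{Lemma}\label{rational}
The quotient $Z/\pm1$ is rational over $\Q$.
\end{Lemma}
\begin{proof}
The $j$-invariant determines $t$, so a general point of $Z/\pm1$ is determined by the isomorphism class of the elliptic curve with its $s$ marked points. Choose functions $X$ and $Y$ on the curve, regular except for poles of orders $2$ and $3$ at the origin, such that $P_0=(0,0)$ and $P_1=(1,0)$. Then $X$ is unique, $Y$ is unique up to a scalar, and
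\[
Y^2+a_1XY+a_3Y=a_0X^3+a_2X^2+a_4X+a_6 .
\]
Here $a_3\neq0$, because $2P_0\neq 0$.

If $s=2$, fix the scalar by requiring $a_3=1$. Since $a_6=0$ and $a_0+a_2+a_4=0$, the map $(a_0,a_1,a_2)$ from $Z/\pm1$ to $\A^3$ is generically injective, hence birational.

If $s=4$ or $s=6$, fix the scalar by requiring $Y(P_2)=1$. The marked points then have $2s-5$ remaining coordinates. The condition that they lie on the curve is a system of $s$ affine linear equations in the six coefficients $a_i$. At a general point of $Z$ this system has rank $s$, because $1,X,Y,X^2,XY,X^3$ are linearly independent on the curve. We obtain a generically injective map from $Z/\pm1$ to a bundle of affine spaces of dimension $6-s$ over an open subset of $\A^{2s-5}$. The target is rational over $\Q$ and has dimension $s+1$, so the map is birational.
\end{proof}

Let $\Lambda=\Z^s$, with basis $e_0,\dots,e_{s-1}$. We call its elements \emph{forms}, and we view them as homomorphisms $E^s\to E$ through $e_j(P)=P_j$. For a form $\ell$ we define a rational function on $Z$ by
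\[
x_\ell=x\circ\ell\quad\text{if }\ell\neq\mathbf 0,\qquad x_{\mathbf 0}=t .
\]
Given a matrix $T\in\mathrm{GL}_s(\Z)$, acting on $E^s$, we write $\ell^{(i)}=\ell\circ T^i$. For such a matrix and a non-zero form $\ell$, consider the birational transformation
\[
(P,z)\longmapsto\big(TP,\ u(\ell(P))\,z\big)
\]
of $Z\times\PP^1$, which fixes $t$. It commutes with $P\mapsto-P$. By Lemma \ref{rational} it induces a birational transformation $f_{T,\ell}$ of $\PP^{s+2}$, defined over $\Q$. The $n$-th iterate multiplies $z$ by
\[
U_n=\prod_{i=0}^{n-1}u\circ\ell^{(i)} .
\]

\begin{Theorem}\label{expansion}
Consider the two lists
\[
\mathcal L_0=(\mathbf 0,e_0,\dots,e_{s-1}),\qquad \mathcal L_n=(\mathbf 0,e_0^{(n)},\dots,e_{s-1}^{(n)}).
\]
Then $\deg_p(f_{T,\ell}^n)\asymp A_p(n)+A'_p(n)$, where the brackets below are taken on $Z$ and
\begin{enumerate}
\item $A_p(n)$ is the sum of $[x_{m_0},\dots,x_{m_s}]$ over all choices of $s+1$ entries of the two lists, of which $p-1$ or $p$ come from $\mathcal L_n$;
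\item $A'_p(n)$ is the sum of $[U_n,x_{m_1},\dots,x_{m_s}]$ over all choices of $s$ entries of the two lists, of which $p-1$ come from $\mathcal L_n$.
\end{enumerate}
\end{Theorem}
\begin{proof}
Apply Lemma \ref{degrees} to the transcendence basis $t,x_{e_0},\dots,x_{e_{s-1}},z$, which is invariant under $P\mapsto -P$. Computing the brackets on the double cover $Z\times\PP^1$ multiplies them by $2$. A bracket containing neither $z$ nor $U_nz$ vanishes. A bracket containing exactly one of them equals the bracket on $Z$ of its other entries. A bracket containing both equals the bracket on $Z$ of $U_n$ and its other entries.
\end{proof}

\section{Degrees as Heights}\label{section3}

We now estimate the brackets in Theorem \ref{expansion}. All implied constants in this section are absolute.

\subsection{Global heights}

Let $\kappa$ be an algebraic closure of the rational function field $\C(c_1,\dots,c_s)$, and let $K=\kappa(t)$. Let $h$ be the Weil height on $\overline K$, normalized by $h(t)=1$. Thus $h$ vanishes on $\kappa$, and $h(g)=[L:\kappa(g)]/[L:K]$ if $g$ is a non-constant element of a finite extension $L$ of $K$. The canonical height $\hh$ is a non-negative quadratic form on $E(\overline K)$ with $\hh=\frac12h\circ x+O(1)$.

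A \emph{frame} is a tuple $\m=(m_1,\dots,m_s)$ of linearly independent forms. Given a frame, we put $D=|\det\m|$ and
\[
\|\ell\|=\max_j|q_j|\quad\text{for }\ell=\sum_j q_jm_j,\quad q_j\in\Q .
\]
By Cramer's rule, $D\|\ell\|$ is the largest absolute value of a determinant obtained from $\m$ by replacing one entry with $\ell$. We also put
\[
\Sigma=\{P\in E(\overline K)^s:\ x(m_j(P))=c_j\text{ for }1\leq j\leq s\}.
\]
This is a finite set, stable under $\mathrm{Gal}(\overline K/K)$. We write $\EE$ for the average over $P\in\Sigma$. Since $h(c_j)=0$, we have $\hh(m_j(P))=O(1)$ on $\Sigma$, and therefore
\begin{equation}\label{small}
\hh(\ell(P))=O(\|\ell\|^2)\qquad\text{for all }P\in\Sigma,\ \ell\in\Lambda .
\end{equation}

\begin{Lemma}\label{height}
Every non-zero $g\in\C(Z)$ is defined and non-zero at the points of $\Sigma$, and
\[
[g,x_{m_1},\dots,x_{m_s}]=2^sD^2\,\EE\,h(g(P)).
\]
\end{Lemma}
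\begin{proof}
The isogeny $\m:E^s\to E^s$ has degree $D^2$. Hence $\C(Z)$ has degree $2^sD^2$ over the purely transcendental field $\C(t,x_{m_1},\dots,x_{m_s})$. Identify $x_{m_j}$ with $c_j$. Then $\Sigma$ is the set of embeddings of $\C(Z)$ in $\overline K$ over this field. This proves the first assertion and shows that $|\Sigma|=2^sD^2$.

If $g$ is algebraic over $\C(c_1,\dots,c_s)$, both sides of the formula vanish. Otherwise, write $\C(Z)\otimes_{\C(c_1,\dots,c_s)}\kappa$ as a product of finite extensions $L_i$ of $K$. The left side is $\sum_i[L_i:\kappa(g)]$. The field $L_i$ accounts for $[L_i:K]$ points of $\Sigma$, and at each of them $g$ has height $[L_i:\kappa(g)]/[L_i:K]$.
\end{proof}

For forms $\ell_0,\dots,\ell_s$, let $\delta(\ell_0,\dots,\ell_s)$ be the largest absolute value of the determinant of $s$ of them.

\begin{Lemma}\label{upper}
For all forms $\ell_0,\dots,\ell_s$ we have
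\[
[x_{\ell_0},x_{\ell_1},\dots,x_{\ell_s}]=O\big(\delta(\ell_0,\dots,\ell_s)^2\big).
\]
If $U_n$ is the multiplier of $f^n_{T,\ell}$, then
\[
[U_n,x_{\ell_1},\dots,x_{\ell_s}]=O\Big(\sum_{i=0}^{n-1}\delta(\ell^{(i)},\ell_1,\dots,\ell_s)^2\Big).
\]
\end{Lemma}
\begin{proof}
If $\delta(\ell_0,\dots,\ell_s)=0$, all the $x_{\ell_j}$ lie in the function field of an abelian variety of dimension at most $s-1$ over $\C(t)$, so the first bracket vanishes. Otherwise we may reorder the forms so that $(\ell_1,\dots,\ell_s)$ is a frame with $D=\delta(\ell_0,\dots,\ell_s)$. Then $\|\ell_0\|\leq1$. It follows that $h(x_{\ell_0}(P))=O(1)$ on $\Sigma$, by \eqref{small} if $\ell_0\neq\mathbf 0$ and because $h(t)=1$ if $\ell_0=\mathbf 0$. Lemma \ref{height} now gives the first bound.

The function $u\circ\ell^{(i)}$ is a fixed rational function of $x_{\mathbf 0}$ and $x_{\ell^{(i)}}$. Moreover $\delta(\mathbf 0,\ell_1,\dots,\ell_s)\leq\delta(\ell^{(i)},\ell_1,\dots,\ell_s)$. So the second bound follows from the first and Lemma \ref{bracket}.
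\end{proof}

\subsection{Local heights}

The second bound in Lemma \ref{upper} ignores cancellation between the factors of $U_n$. To detect it we work one place at a time. For each point of the $t$-line $\PP^1_\kappa$, fix an extension $v$ of its normalized valuation to $\overline K$. Since $\Sigma$ is Galois stable, the product formula gives
\begin{equation}\label{product}
\EE\,h(g(P))=\tfrac12\,\EE\sum_v|v(g(P))|\qquad\text{for }0\neq g\in\C(Z).
\end{equation}
Let $B_2$ be the function on $\R/\Z$ which equals $\alpha^2-\alpha+\frac16$ for $0\leq\alpha\leq1$. With $\chi(\alpha)=\exp(2\pi\sqrt{-1}\,\alpha)$, its Fourier series is
\begin{equation}\label{bernoulli}
B_2(\alpha)=\sum_{a\neq0}\frac{\chi(a\alpha)}{2\pi^2a^2}.
\end{equation}

We use the following standard properties of the N\'eron local heights $\hh_v:E(\overline K)\setminus\{0\}\to\R$. See \cite[Chapters III and IV]{Lan78} and \cite[Theorems VI.1.1, VI.2.1, VI.4.1, VI.4.2]{Sil94}, and \cite{HS88} for their use over function fields.
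\begin{enumerate}
\item The sums of $\hh$ and of $\sum_v\hh_v$ over any Galois orbit of non-zero points are equal.
\item If $2Q\neq0$, then $\hh_v(2Q)=4\hh_v(Q)+v(2y(Q))-\frac14v(\Delta)$.
\item If $v(j)\geq0$, then $\hh_v\geq0$.
\item Suppose that $v(j)<0$, and let $q$ be the Tate parameter, so that $v(q)=-v(j)$. If $Q$ corresponds under the Tate uniformization to $w$ with $0\leq v(w)<v(q)$, then
\[
\hh_v(Q)=\tfrac12B_2\big(v(w)/v(q)\big)\,v(q)+v(1-w).
\]
\end{enumerate}
The $j$-invariant of our curve has a single pole $v_0$, at $t=-27/4$, and $v_0(q)=1$. Hence $Q\mapsto v_0(w)$ defines a homomorphism $\rho:E(\overline K)\to\Q/\Z$. By properties 3 and 4 there are functions $\iota_v\geq0$ such that
\[
\hh_{v_0}=\tfrac12B_2\circ\rho+\iota_{v_0},\qquad \hh_v=\iota_v\quad\text{for }v\neq v_0 .
\]
Property 2 says that $v(u(Q))=4\hh_v(2Q)-16\hh_v(Q)$. Therefore
\begin{equation}\label{valuation}
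v(u(Q))=4\iota_v(2Q)-16\iota_v(Q)+
\begin{cases}\phi(\rho(Q))&\text{if }v=v_0,\\ 0&\text{if }v\neq v_0,\end{cases}
\end{equation}
where $\phi(\alpha)=2B_2(2\alpha)-8B_2(\alpha)$. Explicitly, $\phi(\alpha)=4|\alpha|-1$ for $|\alpha|\leq\frac12$, and
\begin{equation}\label{fourier}
\phi(\alpha)=\sum_{a\text{ odd}}\gamma_a\chi(a\alpha),\qquad\gamma_a=-\frac{4}{\pi^2a^2}.
\end{equation}

For $P\in\Sigma$ let $\theta=(\theta_0,\dots,\theta_{s-1})\in(\Q/\Z)^s$ be given by $\theta_j=\rho(P_j)$. Then $\rho(\ell(P))=\ell(\theta)$ for every form $\ell$. We regard $\theta$ as a random variable on $\Sigma$.

\begin{Lemma}\label{invariance}\leavevmode
\begin{enumerate}
\item The distribution of $\theta$ is invariant under translation by the group
\[
G=\{\tau\in(\Q/\Z)^s:\ m_1(\tau)=\dots=m_s(\tau)=0\}.
\]
\item For every form $\ell\neq\mathbf 0$ there is an integer $M\geq1/\|\ell\|$ such that the distribution of $\ell(\theta)$ is invariant under translation by $1/M$. In particular, $\EE\,\chi(\ell(\theta))=0$ if $0<\|\ell\|<1$.
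\end{enumerate}
\end{Lemma}
\begin{proof}\leavevmode
\begin{enumerate}
\item Write $\tau\in G$ as $(b_0,\dots,b_{s-1})/N$ with integers $b_i$ and $N\geq1$. An $N$-th root of $q$ gives a point $Q\in E(\overline K)$ with $NQ=0$ and $\rho(Q)=1/N$. Every $m_j$ kills the point $(b_0Q,\dots,b_{s-1}Q)$. Translation by this point therefore permutes $\Sigma$, and it adds $\tau$ to $\theta$.
\item Let $M$ be the order of $\ell$ in the finite group $\Lambda/\sum_j\Z m_j$. The non-zero form $M\ell$ is an integer combination of the $m_j$, so $M\|\ell\|\geq1$. Since $G$ is the dual of this finite group, $\ell(G)$ is cyclic of order $M$. Now apply part 1.\qedhere
\end{enumerate}
\end{proof}

\begin{Theorem}\label{formula}
Let $\m$ be a frame, and let $\ell_1,\dots,\ell_N$ be non-zero forms. Put
\[
U=\prod_{i=1}^Nu\circ\ell_i,\qquad S=\sum_{i=1}^N\phi(\ell_i(\theta)).
\]
Then
\[
[U,x_{m_1},\dots,x_{m_s}]=2^{s-1}D^2\Big(\EE|S|+O\Big(\sum_{i=1}^N\|\ell_i\|^2\Big)\Big).
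\]
\end{Theorem}
\begin{proof}
Let $\ell$ be any non-zero form. The points of $\Sigma$ lie over the generic point of $Z$, so $\ell(P)\neq0$ on $\Sigma$. Let $M$ be as in Lemma \ref{invariance}. When we average \eqref{bernoulli} at $\alpha=\ell(\theta)$, only the multiples of $M$ contribute. Hence
\[
|\EE\,B_2(\ell(\theta))|\leq\frac1{6M^2}\leq\frac{\|\ell\|^2}6 .
\]
Together with property 1 and \eqref{small}, this gives
\begin{equation}\label{error}
\EE\sum_v\iota_v(\ell(P))=\EE\,\hh(\ell(P))-\tfrac12\,\EE\,B_2(\ell(\theta))=O(\|\ell\|^2).
\end{equation}
The functions $\iota_v$ are non-negative, so \eqref{valuation} implies
\[
\Big|\sum_v|v(U(P))|-|S|\Big|\leq\sum_{i=1}^N\sum_v\big(4\iota_v(2\ell_i(P))+16\iota_v(\ell_i(P))\big).
\]
By \eqref{error}, applied to the forms $\ell_i$ and $2\ell_i$, the right side has average $O(\sum_i\|\ell_i\|^2)$. The theorem follows from \eqref{product} and Lemma \ref{height}.
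\end{proof}

\section{Growth of the Middle Degree}\label{section4}

It remains to choose $T$ and $\ell$ so that the brackets computed by Theorem \ref{formula} dominate all others in Theorem \ref{expansion}. We first estimate $\EE|S|$, using the classical comparison of second and fourth moments.

\begin{Lemma}\label{moments}
Fix $C\geq1$. In Theorem \ref{formula}, suppose that
\begin{enumerate}
\item the forms $\ell_1,\dots,\ell_N$ are pairwise non-proportional;
\item $\|\ell_i\|\leq C/N$ for all $i$;
\item the equation $\ell_{i_1}+\ell_{i_2}=\ell_{i_3}+\ell_{i_4}$ has at most $CN^2$ solutions.
\end{enumerate}
Then $\EE|S|\asymp\sqrt N$ for $N$ large in terms of $C$, with constants depending only on $C$.
\end{Lemma}
\begin{proof}
Put $W_a=\sum_i\chi(a\ell_i(\theta))$ and $S'=\sum_a\gamma_aW_a$, where $a$ runs over the odd integers with $|a|\leq N/(5C)$. Since $|W_a|\leq N$ for every $a$, formula \eqref{fourier} gives $|S-S'|=O(C)$.

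For $a$ and $a'$ in this range, the forms
\[
a\ell_i-a'\ell_{i'}\qquad\text{and}\qquad a(\ell_{i_1}+\ell_{i_2}-\ell_{i_3}-\ell_{i_4})
\]
have norm less than $1$. By Lemma \ref{invariance}, the corresponding characters have average $0$ unless the form vanishes. A form of the first kind vanishes only if $i=i'$ and $a=a'$. Hence
\[
\EE|S'|^2=N\sum_a\gamma_a^2\asymp N,\qquad \EE|W_a|^4\leq CN^2 .
\]
As $\sum_a|\gamma_a|\leq1$, Minkowski's inequality gives $\EE|S'|^4\leq CN^2$. By H\"older's inequality,
\[
\frac{(\EE|S'|^2)^{3/2}}{(\EE|S'|^4)^{1/2}}\leq\EE|S'|\leq(\EE|S'|^2)^{1/2}.
\]
So $\EE|S'|\asymp\sqrt N$, and the same holds for $S$.
\end{proof}

\subsection{The unipotent case}

Let $r\in\{2,3\}$ and $s=2r$. In this subsection we take
\[
T(P_0,\dots,P_{s-1})=(P_0+P_1,\ P_1+P_2,\ \dots,\ P_{s-2}+P_{s-1},\ P_{s-1}),\qquad\ell=e_r,
\]
and we write $f_r=f_{T,\ell}$. This is a birational transformation of $\PP^{2r+2}$. We have
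\[
e_j^{(i)}=\sum_{c=j}^{s-1}\binom{i}{c-j}e_c .
\]
The relevant tuple of forms is
\[
\m_n=\big(e_0,\dots,e_{r-1},e_0^{(n)},\dots,e_{r-1}^{(n)}\big).
\]

\begin{Lemma}\label{determinants}
We have $|\det\m_n|\asymp n^{r^2}$. Let $0\leq i\leq n$. Every choice of $s$ entries other than $\m_n$ from the concatenated list $(\mathcal L_0,\mathcal L_n,e_r^{(i)})$ has determinant $O(n^{r^2-1})$, uniformly in $i$. In particular $\|e_r^{(i)}\|=O(1/n)$ with respect to the frame $\m_n$.
\end{Lemma}
\begin{proof}
The determinant of $\m_n$ is that of the matrix $\big(\binom n{c-j}\big)$, where $0\leq j<r\leq c<2r$. It is a polynomial in $n$ of degree at most $r^2$. For $r=2$ and $r=3$ the coefficients of $n^{r^2}$ are
\[
\det\begin{pmatrix}1/2&1/6\\1&1/2\end{pmatrix}=\frac1{12},\qquad
\det\begin{pmatrix}1/6&1/24&1/120\\1/2&1/6&1/24\\1&1/2&1/6\end{pmatrix}=\frac1{8640}.
\]

A choice containing the zero form has determinant $0$. Any other choice consists of forms $e_{j_1}^{(i_1)},\dots,e_{j_s}^{(i_s)}$ with $0\leq i_a\leq n$. The coefficient of $e_c$ in $e_{j_a}^{(i_a)}$ is at most $n^{c-j_a}$, so the determinant has absolute value at most
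\[
s!\,n^{r(2r-1)-(j_1+\dots+j_s)} .
\]
The tuple $\m_n$ consists of exactly those non-zero entries whose lower index is less than $r$, and its lower indices have sum $r(r-1)$. For every other choice the sum is at least $r(r-1)+1$, which gives the bound. The last assertion follows from Cramer's rule.
\end{proof}

For the rest of this subsection $n$ is large, norms and averages refer to $\m_n$, and
\[
S_n=\sum_{i=0}^{n-1}\phi\big(e_r^{(i)}(\theta)\big).
\]

\begin{Lemma}\label{sums}
If $r=3$, then $\EE|S_n|\asymp\sqrt n$. If $r=2$, then $\EE|S_n|\asymp\log n$.
\end{Lemma}
\begin{proof}
First let $r=3$. The forms $e_3^{(i)}=e_3+ie_4+\binom i2e_5$ are pairwise non-proportional. The sum $e_3^{(i)}+e_3^{(i')}$ determines $i+i'$ and $i^2+i'^2$, and hence the unordered pair $\{i,i'\}$. So the equation in Lemma \ref{moments} has at most $2n^2$ solutions. By Lemma \ref{determinants}, the remaining hypothesis of that lemma also holds.

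Now let $r=2$, so that $e_2^{(i)}=e_2+ie_3$. Put $\psi_n(\alpha)=\sum_{i=0}^{n-1}\chi(i\alpha)$. By \eqref{fourier}, $S_n$ differs by $O(1)$ from
\[
S'=\sum_{a\text{ odd},\ |a|\leq n/5}\gamma_a\,\chi(a\theta_2)\,\psi_n(a\theta_3).
\]
Since $ne_3=e_2^{(n)}-e_2$, Lemma \ref{determinants} gives $\|e_3\|=O(n^{-2})$. We will use the following elementary fact. If a function on $\R/\Z$ has total variation $V$, its average over any coset of $\frac1M\Z/\Z$ differs from its integral by at most $V/M$.

For $|\alpha|\leq\frac12$ we have $|\psi_n(\alpha)|\leq\min(n,1/(2|\alpha|))$. This majorant has integral $O(\log n)$ and variation at most $2n$. For $0<|a|\leq n/5$ we have $\|ae_3\|=O(1/n)$. Lemma \ref{invariance}, applied to $ae_3$, therefore gives $\EE|\psi_n(a\theta_3)|=O(\log n)$ uniformly in $a$. Hence $\EE|S'|=O(\log n)$.

For the lower bound, put $g=\gcd\big(n,\binom n2\big)\geq n/2$. The group $G$ of Lemma \ref{invariance} contains $(0,0,1/g,0)$. Choose a function $\epsilon$ of modulus $1$ with $\epsilon\psi_n=|\psi_n|$. Multiply $S'$ by $\chi(-\theta_2)\epsilon(\theta_3)$ and take the average. The terms with $a\neq1$ vanish by invariance under $\theta_2\mapsto\theta_2+1/g$, because $0<|a-1|<g$. Thus
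\[
\EE|S'|\geq|\gamma_1|\,\EE|\psi_n(\theta_3)| .
\]
The integral of $|\psi_n|$ is $\asymp\log n$, by the usual estimate for the Dirichlet kernel. Its variation is at most $\sup|\psi_n'|\leq\pi n^2$. As $\|e_3\|=O(n^{-2})$, Lemma \ref{invariance} shows that $\EE|\psi_n(\theta_3)|$ differs from this integral by $O(1)$. This proves the lower bound.
\end{proof}

\begin{Theorem}\label{unipotent}
We have
\[
\deg_4(f_3^n)\asymp n^{37/2},\qquad\deg_3(f_2^n)\asymp n^8\log n,
\]
and $\deg_p(f_r^n)=O(n^{2r^2})$ for $p\neq r+1$. In particular $f_2$ and $f_3$ have zero entropy.
\end{Theorem}
\begin{proof}
We use Theorem \ref{expansion}. By Lemmas \ref{upper} and \ref{determinants}, $A_p(n)=O(n^{2r^2})$ for every $p$.

Consider a term $[U_n,x_{m_1},\dots,x_{m_s}]$ of $A'_p(n)$ which comes from a choice other than $\m_n$. Lemma \ref{determinants} gives $\delta(e_r^{(i)},m_1,\dots,m_s)=O(n^{r^2-1})$ for $0\leq i<n$. By Lemma \ref{upper}, this term is $O(n^{2r^2-1})$.

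The choice $\m_n$ has $r$ entries from $\mathcal L_n$, so it occurs exactly when $p=r+1$. By Theorem \ref{formula} and Lemma \ref{determinants}, it contributes
\[
2^{s-1}(\det\m_n)^2\big(\EE|S_n|+O(1/n)\big).
\]
By Lemma \ref{sums}, this is $\asymp n^{18}\sqrt n$ for $r=3$ and $\asymp n^8\log n$ for $r=2$.
\end{proof}

\subsection{The hyperbolic case}

Now take $s=2$, $T(P_0,P_1)=(P_1,P_0+P_1)$ and $\ell=e_0$. Write $f_1=f_{T,\ell}$ for the resulting birational transformation of $\PP^4$. Let $\omega=(1+\sqrt5)/2$, so that $\omega^2=(3+\sqrt5)/2$.

\begin{Theorem}\label{hyperbolic}
We have $\deg_2(f_1^n)\asymp\sqrt n\,\omega^{2n}$, and $\deg_p(f_1^n)=O(\omega^{2n})$ for $p\neq2$.
\end{Theorem}
\begin{proof}
Here $\mathcal L_0=(\mathbf 0,\ell^{(0)},\ell^{(1)})$ and $\mathcal L_n=(\mathbf 0,\ell^{(n)},\ell^{(n+1)})$. The number $|\det(\ell^{(i)},\ell^{(i')})|$ is the Fibonacci number of index $|i-i'|$. By Lemma \ref{upper}, $A_p(n)=O(\omega^{2n})$, and each term of $A'_p(n)$ satisfies
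\[
[U_n,x_{m_1},x_{m_2}]=O\big(n\det(m_1,m_2)^2+\omega^{2n}\big).
\]
This is $O(\omega^{2n})$ except for the four frames $(\ell^{(b)},\ell^{(b')})$ with $b\in\{0,1\}$ and $b'\in\{n,n+1\}$. These occur exactly when $p=2$.

Fix one of the four frames. Then $D\asymp\omega^n$, and Cramer's rule gives
\[
\|\ell^{(i)}\|=O(\omega^{-i}+\omega^{i-n})\qquad\text{for }0\leq i<n .
\]
So $\sum_i\|\ell^{(i)}\|^2=O(1)$. By Theorem \ref{formula}, it suffices to show that $S=\sum_{i=0}^{n-1}\phi(\ell^{(i)}(\theta))$ satisfies $\EE|S|\asymp\sqrt n$.

Discard $O(\log n)$ indices at each end, so that the remaining forms have norm at most $1/n$. Since $|\phi|\leq1$, this changes $S$ by $O(\log n)$. The forms are pairwise non-proportional. The homomorphism $\Lambda\to\R$ given by $e_0\mapsto1$ and $e_1\mapsto\omega$ sends $\ell^{(i)}$ to $\omega^i$. If $\omega^i+\omega^{i'}=\sigma$, the larger summand lies in $[\sigma/2,\sigma]$, which contains at most two powers of $\omega$. So there are at most four ordered pairs $(i,i')$ with a given sum $\ell^{(i)}+\ell^{(i')}$. Lemma \ref{moments} now applies and gives the required estimate.
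\end{proof}

The theorems of the introduction follow by adding coordinates.

\begin{proof}[Proof of Theorems \ref{main} and \ref{variants}]
Let $r\in\{1,2,3\}$ and $d=2r+2+k$ with $k\geq0$. Let $f$ be the transformation $f_r\times\mathrm{id}$ of $\PP^{2r+2}\times\A^k$, viewed as a birational transformation of $\PP^d$. Apply Lemma \ref{degrees} to the affine coordinates of the two factors. A bracket vanishes unless each of the $k$ new coordinates occurs in it exactly once. Hence
\[
\deg_p(f^n)\asymp\sum_{p-k\leq p'\leq p}\deg_{p'}(f_r^n),
\]
where terms with $p'<0$ or $p'>2r+2$ are omitted. In particular $f$ has zero entropy if $f_r$ does.

If $r+1\leq p\leq d-r-1$, the sum contains the term $p'=r+1$. By Theorems \ref{unipotent} and \ref{hyperbolic}, this term dominates the others. Taking $r=3$ proves Theorem \ref{main}. Taking $r=2$ and $r=1$ proves the two parts of Theorem \ref{variants}.
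\end{proof}

\end{document}
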